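\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bO}{{\mathbb O}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
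\newcommand{\cU}{\mathcal U}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}

\begin{document}

\title{Affine Springer fibers are Lagrangian fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the affine Springer fiber of every topologically nilpotent regular semisimple element, homogeneous or not, is homeomorphic to a fiber of a completely integrable system. We deduce that all affine Spaltenstein varieties, and all reduction type strata, are equidimensional.
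\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

\begin{Emp}\label{E:finite}
{\bf Springer fibers as Lagrangians.}
Let $L$ be a connected complex reductive group of rank $r$, with Lie algebra $\fl$ and nilpotent cone $\cN_L$. Let $\bO\subset\cN_L$ be the orbit of an element $e$. The Springer fiber over $e$ has dimension
\[
d_\bO=\tfrac12(\dim L-r-\dim\bO).
\]
The Slodowy slice $S_e\subset\fl$ has dimension $r+2d_\bO$, and the map $S_e\to[\fl/L]$ is smooth. The preimage $\wt S_e$ of $S_e\cap\cN_L$ under the Springer resolution is the {\em Slodowy variety}. It is symplectic of dimension $2d_\bO$, and it contains the Springer fiber as a Lagrangian subvariety.
\end{Emp}

\begin{Emp}\label{E:problem}
{\bf The affine problem.}
Let $\Fl_\gm$ be the affine Springer fiber of a topologically nilpotent regular semisimple element $\gm$ of a loop algebra. For {\em homogeneous} $\gm$, Bezrukavnikov, Boixeda Alvarez, McBreen and Yun~\cite{BBMY} found an analog of $\wt S_e$. It is a symplectic algebraic space with a completely integrable system, one of whose fibers is homeomorphic to $\Fl_\gm$. Such a space is what allows one to speak of microlocal sheaves on $\Fl_\gm$. Boixeda Alvarez and Hoang~\cite[Section 1]{BH} point out that it is available only in the homogeneous case, and raise the problem of constructing it for other elements.

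We construct such an integrable system for every $\gm$.

The construction also settles a second problem. Following questions of Y.~Li and D.~Sage, it is shown in~\cite{BH} that affine Spaltenstein varieties are equidimensional when $\gm$ is {\em very minimal}, that is, a generic lift of a certain kind of a regular nilpotent element of a Levi subalgebra. We prove this for every $\gm$ and every parahoric subgroup. By contrast, ordinary Spaltenstein varieties need not be equidimensional~\cite{Sp}.
\end{Emp}

The next three subsections fix the terms needed for precise statements.

\begin{Emp}\label{E:asf}
{\bf Affine Springer fibers.}
(a) Let $G$ be a simply connected semisimple group over $\CC$, of rank $r$ and with Lie algebra $\g$. Set $F=\CC\ls t$, and fix an Iwahori subgroup $I\subset G(F)$. The letter $P$ denotes a parahoric subgroup containing $I$. We write $P^+$ for its pro-unipotent radical, set $L=P/P^+$, and denote the Lie algebras by $\fp,\fp^+,\fl$.

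(b) Throughout, $\gm\in\g(F)$ is topologically nilpotent and regular semisimple. We set
\[
\Fl^P_\gm:=\{gP\in G(F)/P\mid \Ad(g^{-1})\gm\in\fp\},
\]
with the reduced structure, and $\Fl_\gm:=\Fl^I_\gm$. Let $\dt:=\dim\Fl_\gm$.

(c) By~\cite{KL}, each $\Fl^P_\gm$ is a non-empty connected scheme, locally of finite type, with at most countably many irreducible components, all of them projective. It is projective if $\gm$ is elliptic.
\end{Emp}

\begin{Emp}\label{E:red}
{\bf Stratification by reduction type.}
(a) For $gP\in\Fl^P_\gm$, the image of $\Ad(g^{-1})\gm$ in $\fl$ is nilpotent. For a nilpotent orbit $\bO\subset\fl$, let $\Fl^P_{\gm,\bO}\subset\Fl^P_\gm$ be the locus where this image lies in $\bO$ (compare~\cite{Y1}). The stratum of the zero orbit is the {\em affine Spaltenstein variety}.

(b) Over $\Fl^P_{\gm,\bO}$, the fibers of $\Fl_\gm\to\Fl^P_\gm$ are Springer fibers of dimension $d_\bO$. Therefore
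\begin{equation}\label{Eq:upper}
\dim\Fl^P_{\gm,\bO}\leq\dt-d_\bO.
\end{equation}
\end{Emp}

\begin{Emp}
{\bf Integrable systems.}
(a) Our algebraic spaces are quasi-separated and locally of finite type over $\CC$. We call such a space {\em symplectic} if it is smooth and equipped with a closed non-degenerate $2$-form. A closed subset is {\em Lagrangian} if its smooth locus is.

(b) A {\em completely integrable system} on a symplectic space $M$ of dimension $2d$ is a flat morphism $H\colon M\to\bA^d$ whose components Poisson commute and all of whose fibers are Lagrangian.
\end{Emp}

\begin{Thm}\label{T:A}
For every $\gm$ there exist a connected separated symplectic algebraic space $M_\gm$ of dimension $2\dt$, a completely integrable system $H\colon M_\gm\to\bA^\dt$, and a finite bijective morphism $\Fl_\gm\to H^{-1}(0)$.
\end{Thm}

\begin{Thm}\label{T:B}
For every $\gm$, every $P$ and every nilpotent orbit $\bO\subset\fl$, the following hold.

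(a) The stratum $\Fl^P_{\gm,\bO}$ is either empty or equidimensional of dimension $\dt-d_\bO$.

(b) Its closure is the union of the strata $\Fl^P_{\gm,\bO'}$ with $\bO'\subset\ov\bO$. In particular, it is non-empty as soon as one of these strata is.
\end{Thm}

\begin{Emp}
{\bf Scope of the results.}
(a) For elliptic $\gm$, Theorem~\ref{T:A} presents $\Fl_\gm$, up to homeomorphism, as a degeneration of abelian varieties of dimension $\dt$ (Corollary~\ref{C:ell}).

(b) For $P=G(\CC\ps t)$, Yun~\cite[Section 1]{Y2} proved that~\eqref{Eq:upper} is an equality for non-empty strata, and he proved the last sentence of Theorem~\ref{T:B}(b). His argument uses a perverse filtration, and it also works in large positive characteristic. For the same $P$, equidimensionality is proved in~\cite{BH} when $\gm$ is very minimal and $\bO$ is a Richardson orbit. We do not use these results.

(c) As in~\cite{BBMY}, the ambient space is an algebraic space, and $\Fl_\gm$ is identified with the Lagrangian up to a finite homeomorphism. Our space depends on a polynomial approximation of $\gm$, and we do not construct a contracting $\Gm$-action on it.

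(d) For a very minimal lift $\gm$ of $e$, it is further expected in~\cite{BH} that the ambient space contains $\wt S_e$ as an open subset. We prove only an \'etale local form of this, but for all $\gm$ (Proposition~\ref{P:slodowy}).
\end{Emp}

\begin{Emp}
{\bf Strategy of the proof.}
(a) We replace $\gm$ by a Laurent polynomial with the same affine Springer fibers, and view $\gm\,dt/t$ as a Higgs field on $\bP^1$. Higgs bundles with the polar part of $\gm$ at $\infty$ and with an Iwahori structure at $0$ form a symplectic space.

(b) This space is in general too large. The roots of a non-homogeneous $\gm$ vanish at some points of $\Gm$. For a general approximation these points give nodes of the cameral curve, and each of them adds $2$ to the dimension.

(c) We cut down to the locus where all the nodes persist and the Higgs field is semisimple at each of them. The positions of the nodes are allowed to move. The main technical step is that this locus is again symplectic, and that the Hitchin Hamiltonians still commute on it. Its dimension is $2\dt$, and its Hitchin fiber through $\gm$ is homeomorphic to $\Fl_\gm$.

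(d) Prescribing the residue at $0$ to lie in $\bO$ gives a symplectic space of dimension $2(\dt-d_\bO)$. So every component of every Hitchin fiber in it has dimension at least $\dt-d_\bO$, and this meets the upper bound~\eqref{Eq:upper}.
\end{Emp}

\begin{Emp}
{\bf Earlier ideas that we use.}
The relation between affine Springer fibers and Hitchin fibers is due to Laumon~\cite{La}, who used rational spectral curves for $\mathrm{GL}_n$, and to Ng\^o~\cite{Ng}. Working on $\bP^1$ with a wild level structure at $\infty$ is the idea of~\cite{BBMY}. We impose this structure by Hamiltonian reduction, as in~\cite{Ma} and~\cite{Bo}. In rank two, Hitchin~\cite{Hi} observed that loci of the kind considered in step~(c) carry integrable systems of their own. In step~(d), a lower bound for the fibers of a map with irreducible source is compared with the known dimension of $\Fl_\gm$. This device was used for the affine Steinberg variety in~\cite{FKV}.
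\end{Emp}

\begin{Emp}
{\bf Plan of the paper.}
Section~\ref{S:pol} puts $\gm$ in polynomial form and defines the level group at $\infty$. Section~\ref{S:higgs} constructs the symplectic spaces, assuming Proposition~\ref{P:main}. Section~\ref{S:fiber} identifies the Hitchin fiber, and Section~\ref{S:proofs} deduces the theorems. Proposition~\ref{P:main} is proved in Section~\ref{S:main}.
\end{Emp}

\section{Polynomial elements}\label{S:pol}

\begin{Emp}\label{E:not}
{\bf Notation.}
(a) Let $T\subset G$ be a maximal torus, with Lie algebra $\ft$, root system $R$ and Weyl group $W$. Let $\kappa$ be the Killing form. Choose homogeneous generators $\chi_1,\dots,\chi_r$ of $\CC[\g]^G$, and let $\chi\colon\g\to\bA^r$ be the resulting map.

(b) Let $w\in W$. Choose a lift $\dot w\in G$ of finite order $m$, a primitive $m$-th root of unity $\zeta$, and a maximal torus $T'\ni\dot w$. Among the cocharacters $\lambda$ of $T'$ with $\lambda(\zeta)=\dot w$, choose a shortest one. Since we may change $\lambda$ by $m$ times a coroot, we have
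\begin{equation}\label{Eq:small}
|\langle\beta,\lambda\rangle|\leq m\quad\text{for every root $\beta$ of $T'$}.
\end{equation}

(c) Set $s=t^{1/m}$, $u=s^{-1}$ and $b=\lambda(s)\in G(\CC[s^{\pm1}])$. Then $b(\zeta s)=\dot w\,b(s)$. Hence the elements $\Ad(b^{-1})x$, where $x\in\ft\ls s$ satisfies
\begin{equation}\label{Eq:equiv}
x(\zeta s)=w\,x(s),
\end{equation}
form a Cartan subalgebra of $\g(F)$. By~\cite[\S1]{KL}, every Cartan subalgebra of $\g(F)$ is conjugate to one of these.

(d) We may therefore assume that $\gm=\Ad(b^{-1})x$, where $x\in s\ft\ps s$ satisfies~\eqref{Eq:equiv}. The dimension formula of~\cite{KL} and~\cite{Be} reads
\begin{equation}\label{Eq:dim}
2\dt+r=\dim\ft^w+\frac1m\sum_{\al\in R}\ord_s\al(x).
\end{equation}

(e) We call $x$ {\em good} if it is a polynomial in $s$ and all zeros of $\prod_{\al>0}\al(x)$ in $\CC^\times$ are simple.
\end{Emp}

\begin{Lem}\label{L:good}
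One can replace $x$ by a good element without changing the varieties $\Fl^P_\gm$ and their strata.
\end{Lem}

\begin{proof}
The gradient of $\chi_i$ with respect to $\kappa$ is a $G$-equivariant polynomial map $\nabla\chi_i\colon\g\to\g$. Choose $c$ such that $t^c\nabla\chi_i(\fp)\subset\fp^+$ for all $i$ and all $P$. By Kostant's theorem, the elements $t^c\nabla\chi_i(\gm)$ form an $F$-basis of the centralizer of $\gm$. Let $\Lambda(\gm)$ be their $\CC\ps t$-span. Then
\[
\Ad(g^{-1})\Lambda(\gm)\subset\fp^+\quad\text{for all }gP\in\Fl^P_\gm.
\]
If $\gm'$ commutes with $\gm$ and is close enough to it, then $\Lambda(\gm')=\Lambda(\gm)\ni\gm'-\gm$. So $\gm$ and $\gm'$ have the same affine Springer fibers and the same strata.

It remains to approximate $x$ by good elements. Fix a large $j$, and let $x_0$ be the truncation of $x$ modulo $s^{mj}$. Consider the affine space of polynomials $x_0+s^{mj}x_1$, where $x_1\in\ft[s]$ satisfies~\eqref{Eq:equiv} and has degree less than $2m$. By the Chinese remainder theorem, it maps onto the space $\ft\oplus\ft$ of $1$-jets at any given $s_0\in\CC^\times$. The jets for which two positive roots vanish, or one root vanishes to second order, form a subset of codimension at least $2$. Since $s_0$ varies in a curve, a general member of our affine space is good.
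\end{proof}

\begin{Emp}\label{E:Y}
{\bf The set $Y_\gm$.}
From now on $x$ is good. Thus $x\in s\ft[s]$ and $\gm\in\g[t^{\pm1}]$. Let $Y_\gm\subset\Gm$ be the set of values of $t$ at which $\gm$ is not regular semisimple, and set $n:=|Y_\gm|$. Each point of $Y_\gm$ has $m$ preimages on the $s$-line. At each of them exactly one pair of roots $\pm\al$ vanishes on $x$, and it does so to first order. Hence
\begin{equation}\label{Eq:n}
2n=\frac1m\sum_{\al\in R}\bigl(\deg_s\al(x)-\ord_s\al(x)\bigr).
\end{equation}
\end{Emp}

\begin{Emp}\label{E:level}
{\bf Level groups at $\infty$.}
(a) For $j\in\mathbb Z$, consider the $\CC\ps{t^{-1}}$-lattice
\[
\fk_j:=\{\xi\in\g\ls{t^{-1}}\mid\Ad(b)\xi\in u^j\g\ps u\}.
\]
We have $[\fk_i,\fk_j]\subset\fk_{i+j}$. Decomposing $\g$ into eigenspaces of $\dot w$, one sees that the annihilator of $\fk_j$ under the constant term of $\kappa$ is $\fk_{1-j}$.

(b) For $j\geq1$, let $K_j$ be the group of all $g\in G\ls{t^{-1}}$ such that $bgb^{-1}$ lies in $G\ps u$ and is congruent to $1$ modulo $u^j$. This is a pro-unipotent group with Lie algebra $\fk_j$. It is normal in $K_1$, and it contains a congruence subgroup of $G\ps{t^{-1}}$.

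Moreover, $K_1\subset G\ps{t^{-1}}$. Indeed, $g\in K_1$ lies in the big cell attached to $T'$, and its torus coordinate is integral. By~\eqref{Eq:small}, its root coordinates have poles of order less than $m$ in $u$. They are series in $t^{-1}=u^m$, so they have no poles.

(c) Let $K\subset K_1$ be the stabilizer of the coset $\gm+\fk_0$. Its Lie algebra is
\[
\fk=\{\xi\in\fk_1\mid[\xi,\gm]\in\fk_0\}.
\]
Fix $N>\deg_s x$. Then $\gm\in\fk_{1-N}$ and $K_N\subset K$.
\end{Emp}

\begin{Lem}\label{L:infty}
(a) Let $A$ be a $\CC$-algebra, and let $\ph$ be an $A$-point of $\gm+\fk_0$. Then there exists $g\in K(A)$ such that $\Ad(bg)\ph\in x+\ft(A\ps u)$. In particular, if $A$ is a field, then $\ph$ is regular semisimple.

(b) We have $\dim(\fk_0/\fk)=2\dt+r+2n$.
\end{Lem}

\begin{proof}
Let $\fh\subset\g\ls{t^{-1}}$ be the centralizer of $\gm$, and let $\fm$ be its orthogonal complement. Then $\fk_j=(\fk_j\cap\fh)\oplus(\fk_j\cap\fm)$. Every $\al(x)$ has a pole at $u=0$, so $(\ad\gm)^{-1}$ maps $\fk_j\cap\fm$ into $\fk_{j+1}\cap\fm$.

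(a) Suppose that $\ph=\gm+\eta+\eta'$ with $\eta\in\fk_0\cap\fh$ and $\eta'\in\fk_j\cap\fm$, where $j\geq0$. The element $\xi:=(\ad\gm)^{-1}\eta'$ lies in $\fk\cap\fk_{j+1}$, and $\Ad(\exp\xi)\ph\equiv\gm+\eta$ modulo $\fk_{j+1}$. Iterating, we obtain $g$ as a convergent product. The last assertion holds because no root vanishes on an element of $x+\ft(A\ps u)$.

(b) We have $\fk=(\fk_1\cap\fh)\oplus(\ad\gm)^{-1}(\fk_0\cap\fm)$. The first summand has codimension $\dim\ft^w$ in $\fk_0\cap\fh$. The codimension of the second in $\fk_0\cap\fm$ is the order of the pole of $\det(\ad\gm|_\fm)$ at $t=\infty$, which is $\frac1m\sum_{\al\in R}\deg_s\al(x)$. Now apply~\eqref{Eq:dim} and~\eqref{Eq:n}.
\end{proof}

\section{Higgs bundles with nodes}\label{S:higgs}

We fix the parahoric subgroup $P$.

\begin{Emp}
{\bf Bundles.}
(a) Let $\mathcal G$ be the Bruhat--Tits group scheme over $\bP^1$ which equals $G$ away from $0$ and satisfies $\mathcal G(\CC\ps t)=P$. Let $K'$ be one of $K_1,K,K_N$. A {\em $(P,K')$-bundle} is a $\mathcal G$-torsor $E$, together with a reduction to $K'$ of the torsor of its trivializations on the formal disc at $\infty$. The trivializations in this reduction are called {\em admissible}. We define $(P^+,K')$-bundles by choosing in addition a reduction to $P^+$ at $0$.

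The stack of $\mathcal G$-torsors is a smooth algebraic stack, locally of finite type~\cite{He}. Hence so are the stacks $\Bun(P,K')$ and $\Bun(P^+,K')$.

(b) A {\em Higgs field} on $E$ is a section $\ph$ of the adjoint bundle $\ad E$ over $\Gm$. We think of it as the form $\ph\,dt/t$. Its coordinate in a trivialization $e$ is denoted by $\ph_e$, so that $\ph_{eg}=\Ad(g^{-1})\ph_e$.

(c) Let $\cA$ be a vector bundle on $\bP^1$ with the same generic fiber as $\ad E$. We denote by $\cA^\perp$ the sheaf of rational sections $\psi$ of $\ad E$ such that $\kappa(\cA,\psi)\,dt/t$ consists of regular forms. Thus $\cA^\perp\simeq\cA^\vee\otimes\omega$, where $\omega$ is the canonical bundle of $\bP^1$.
\end{Emp}

\begin{Lem}\label{L:rigid}
An automorphism $h$ of a $(P,K_1)$-bundle which fixes a generically regular semisimple Higgs field is trivial.
\end{Lem}

\begin{proof}
Consider the characteristic polynomial of $h$ in a faithful representation of $G$. Its coefficients are regular functions on $\Gm$. They are regular at $0$, because $P$ preserves a lattice. By the definition of $K_1$, they are regular at $\infty$ and take the same values there as for the identity. So they are constant, and $h$ is unipotent. But generically $h$ lies in a torus. Hence $h=1$.
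\end{proof}

\begin{Emp}\label{E:cot}
{\bf The cotangent space.}
(a) For a $(P^+,K_N)$-bundle $E$, let $\cA$ be the extension of $\ad E|_{\Gm}$ given by the lattices $\fp^+$ at $0$ and $\fk_N$ at $\infty$. Then $\cA^\perp$ is given by $\fp$ and $\fk_{1-N}$. The stack $T^*\Bun(P^+,K_N)$ classifies pairs $(E,\ph)$ with $\ph\in H^0(\cA^\perp)$. Let $\cU$ be the open substack where $\ph$ is generically regular semisimple.

(b) The group $\Gamma:=L\times(K_1/K_N)$ acts on $\Bun(P^+,K_N)$, with quotient $\Bun(P,K_1)$. By Lemma~\ref{L:rigid}, the stack $\cU$ is an algebraic space, and $\Gamma$ acts on it freely.

(c) We use the standard description of the cotangent stack of a stack of bundles at points without automorphisms (see~\cite{BR} and~\cite{Ma}). The space $\cU$ is symplectic. Its tangent space at $(E,\ph)$ is $\bH^1(C)$, where
\[
C=[\cA\to\cA^\perp],\qquad\xi\mapsto[\xi,\ph],
\]
is placed in degrees $0$ and $1$. This complex is its own Serre dual, and $\bH^0(C)=\bH^2(C)=0$. A tangent vector is represented by a \v Cech cocycle $(\xi_{ij},\psi_i)$, where $\psi_i-\psi_j=[\xi_{ij},\ph]$ and $\psi_i$ is the variation of $\ph$ on the $i$-th chart. The symplectic form is the Serre duality pairing
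\begin{equation}\label{Eq:form}
\Omega\bigl((\xi,\psi),(\xi',\psi')\bigr)=\Bigl[\bigl(\kappa(\xi_{ij},\psi'_j)-\kappa(\xi'_{ij},\psi_i)\bigr)\frac{dt}{t}\Bigr]\in H^1(\bP^1,\omega)=\CC.
\end{equation}
Comparing the Euler characteristics of $\cA\subset\cA^\perp$, we get
\begin{equation}\label{Eq:dimU}
\dim\cU=\dim L+\dim(\fk_{1-N}/\fk_N).
\end{equation}

(d) The action of $\Gamma$ is a cotangent lift, so it is Hamiltonian. Its moment map
\[
(\mu_0,\mu_\infty)\colon\cU\to\fl\times(\fk_{1-N}/\fk_0)\simeq(\operatorname{Lie}\Gamma)^*
\]
takes the class of $\ph$ modulo $\fp^+$ at $0$ and modulo $\fk_0$ at $\infty$.

(e) The components of $\chi(\ph)$ are polynomials in $t$ of bounded degree. So $(E,\ph)\mapsto\chi(\ph)$ is a $\Gamma$-invariant morphism $f\colon\cU\to V$ to a finite-dimensional vector space. We use the letter $f$ for all maps induced by it.
\end{Emp}

\begin{Emp}\label{E:nodes}
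{\bf Nodes.}
(a) Let $\Sigma\subset\g$ be the set of semisimple elements whose centralizer has dimension $r+2$. The centralizer of $\sigma\in\Sigma$ is $\fz\oplus\fs$, where $\fz$ is its center and $\fs\simeq\mathfrak{sl}_2$. The action map $G\times(\fz\oplus\fs)\to\g$ is smooth at $(1,\sigma)$. It follows that $\Sigma$ is smooth and locally closed of codimension $3$, and that $T_\sigma\Sigma=\fz\oplus[\g,\sigma]$ is the orthogonal complement of $\fs$.

(b) Let $\ph$ be a Higgs field, and let $y\in\Gm$ satisfy $\ph(y)\in\Sigma$. Denote by $\fs_y\subset(\ad E)_y$ the corresponding copy of $\mathfrak{sl}_2$. Let $\ph'_y\in\fs_y$ be the orthogonal projection of $\frac{d\ph}{dt}(y)$, computed in a local trivialization. A change of trivialization alters the derivative by an element of $[(\ad E)_y,\ph(y)]$, so $\ph'_y$ is well defined. We call $y$ a {\em node} of $\ph$ if $\ph'_y$ is regular semisimple in $\fs_y$.

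(c) Let $\cU_n$ be the algebraic space of triples $(E,\ph,Y)$, where $(E,\ph)\in\cU$ and $Y\subset\Gm$ is a set of $n$ nodes of $\ph$. To be precise, evaluation of $\ph$ defines a map
\[
\cU\times(\Gm^n\smallsetminus\text{diagonals})\to[\g/G]^n.
\]
We take the scheme-theoretic preimage of $[\Sigma/G]^n$, pass to the open part where all $n$ points are nodes, and divide by the free action of the symmetric group.
\end{Emp}

The whole construction rests on the next result.

\begin{Prop}\label{P:main}
(a) The space $\cU_n$ is smooth of pure dimension $\dim\cU-2n$, and the pullback of $\Omega$ to $\cU_n$ is non-degenerate.

(b) The components of $f\colon\cU_n\to V$ Poisson commute.
\end{Prop}

We postpone the proof to Section~\ref{S:main} and first draw the consequences.

\begin{Emp}\label{E:M}
{\bf The moduli spaces.}
(a) Let $\cM^+_P$ be the stack of triples $(E,\ph,Y)$, where

\quad$\bullet$ $E$ is a $(P,K)$-bundle;

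\quad$\bullet$ $\ph$ is a Higgs field which lies in $\fp$ at $0$, and in $\gm+\fk_0$ in admissible trivializations at $\infty$;

\quad$\bullet$ $Y$ is a set of $n$ nodes of $\ph$.

\noindent By Lemma~\ref{L:infty}(a), such a $\ph$ is generically regular semisimple. Therefore $\cM^+_P$ is the quotient of $\mu_\infty^{-1}(\gm)\subset\cU_n$ by the free action of $L\times(K/K_N)$. In particular, it is an algebraic space.

(b) The map $\mu_0$ induces a map $\res\colon\cM^+_P\to[\fl/L]$. We denote by $\cM_P$, $\cM_{P,\bO}$ and $\cM_{P,\ov\bO}$ the preimages of $[\cN_L/L]$, $[\bO/L]$ and $[\ov\bO/L]$. For $P=I$ the group $L$ is a torus, so $\cM_I=\cM_{I,\{0\}}$.
\end{Emp}

\begin{Cor}\label{C:red}
(a) The map $\res$ is smooth, and $\cM_P^+$ has pure dimension $2\dt+r$.

(b) The space $\cM_{P,\bO}$ is either empty or symplectic of pure dimension $2(\dt-d_\bO)$. The components of $f$ Poisson commute on it.
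\end{Cor}

\begin{proof}
By Proposition~\ref{P:main}, the space $\cU_n$ is symplectic. The group $\Gamma$ acts on it freely, with moment map $(\mu_0,\mu_\infty)$. The moment map of a free action is smooth. Hence $\mu_\infty^{-1}(\gm)\to\fl$ is smooth, and so is $\res$. By~\eqref{Eq:dimU}, we have
\[
\dim\mu_\infty^{-1}(\gm)=\dim L+\dim(\fk_0/\fk_N)-2n.
\]
Thus $\dim\cM^+_P=\dim(\fk_0/\fk)-2n$, which is $2\dt+r$ by Lemma~\ref{L:infty}(b).

The orbit $\bO$ has codimension $r+2d_\bO$ in $\fl$, which gives the dimension in~(b). The space $\cM_{P,\bO}$ is the Marsden--Weinstein reduction of $\cU_n$ at the coadjoint orbit $\bO\times(K_1\cdot\gm)$. So it is symplectic, and commuting invariant functions on $\cU_n$ descend to commuting functions on it.
\end{proof}

\begin{Emp}
{\bf Example.}
Let $G=\mathrm{SL}_3$ and $\gm=\operatorname{diag}(t,\,t+t^2,\,-2t-t^2)$. Then $m=1$, $\dt=4$ and $Y_\gm=\{-3,-\frac32\}$. Without the condition on nodes we would get a symplectic space of dimension $12$, whereas $\dim\cM_I=8$.
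\end{Emp}

\begin{Lem}\label{L:sep}
The algebraic space $\cM^+_P$ is separated.
\end{Lem}

\begin{proof}
We use the valuative criterion. Let $A\supset\CC$ be a complete discrete valuation ring with uniformizer $\pi$. Let $(E_i,\ph_i,Y_i)$, $i=1,2$, be two $A$-points, and let $h$ be an isomorphism between them over $A[\pi^{-1}]$. Clearly $Y_1=Y_2$. We have to extend $h$ over $A$.

Since $K$ is pro-unipotent, admissible trivializations exist over $A$. By Lemma~\ref{L:infty}(a), we can choose them so that $\Ad(b)\ph_i\in x+\ft(A\ps u)$. In these trivializations, consider $\wt h:=bhb^{-1}$. It is a point of $G$ over the ring
\[
A':=A\ps u[u^{-1},\pi^{-1}].
\]
Its image over $A[\pi^{-1}]\ls u$ is integral and congruent to $1$ modulo $u$. It conjugates one regular element of $\ft$ to another, so it normalizes $T$. The congruence then forces $\wt h\in T(A')$.

The ring $A\ps u$ is factorial, and $u,\pi$ are prime in it. So for a character $\nu$ of $T$ we have $\nu(\wt h)=u^i\pi^j\epsilon$ with $\epsilon\in A\ps u^\times$. Since $\nu(\wt h)\equiv1$ modulo $u$, we get $i=j=0$. Hence $\wt h\in T(A\ps u)$, and therefore $h\in K(A)$.

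Thus $h$ is regular on the completion of $\bP^1_A$ at the point $\infty$ of the special fiber. So it is regular at the generic point of that fiber. Being a section of the affine $\bP^1_A$-scheme $\operatorname{Isom}(E_1,E_2)$ which is defined in codimension one, $h$ extends to $\bP^1_A$. The extension respects the level structures, since $h\in K(A)$, and it respects the Higgs fields by density.
\end{proof}

\section{The Hitchin fiber}\label{S:fiber}

\begin{Emp}
{\bf Construction.}
Set $a:=\chi(\gm)\in V$, and let $\cM_{P,a}$ be the fiber of $f\colon\cM_P\to V$ over $a$.

Every point of $Y_\gm$ is a node of $\gm$. Indeed, \'etale locally $\gm$ is conjugate to $x$, and exactly one pair of roots vanishes on $x$ there, to first order.

Given $gP\in\Fl^P_\gm$, we take the trivial bundle on $\bP^1\smallsetminus\{0\}$ with its trivial level structure, and glue it by means of $g$ to the trivial $\mathcal G$-torsor on the formal disc at $0$. We equip the result with the Higgs field $\gm$ and the set $Y_\gm$. By the Beauville--Laszlo theorem this can be done in families, so we get a morphism
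\[
\iota\colon\Fl^P_\gm\to\cM_{P,a}.
\]
By construction, $\iota^{-1}(\cM_{P,\bO})=\Fl^P_{\gm,\bO}$ as sets.
\end{Emp}

\begin{Lem}\label{L:node}
If $\ph\in\g\ps z$ has a node at $z=0$, then $\ph$ is $G\ps z$-conjugate to an element of $\ft\ps z$.
\end{Lem}

\begin{proof}
We may assume that $\ph(0)\in\ft$. Let $\fz\oplus\fs$ be its centralizer. By the smoothness in~\ref{E:nodes}(a), we can conjugate $\ph$ into $(\fz\oplus\fs)\ps z$ by an element congruent to $1$ modulo $z$. The $\fs$-component of $\ph$ then has the form $z\psi$, where $\psi(0)$ is regular semisimple in $\fs$. By the same argument inside $\fs$, we can conjugate $\psi$ into $(\ft\cap\fs)\ps z$. This does not affect the $\fz$-component.
\end{proof}

\begin{Prop}\label{P:fiber}
The morphism $\iota$ is finite and bijective.
\end{Prop}

\begin{proof}
{\em Injectivity on $\CC$-points.} An isomorphism $\iota(gP)\simeq\iota(g'P)$ is an element $h\in G(\CC[t^{\pm1}])\cap K$ which centralizes $\gm$ and satisfies $hgP=g'P$. Then $bhb^{-1}$ lies in
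\[
T(\CC[s^{\pm1}])=T(\CC)\times s^{X_*(T)}
\]
and is congruent to $1$ modulo $u$. Hence $h=1$.

{\em Surjectivity on $\CC$-points.} Let $(E,\ph,Y)\in\cM_{P,a}(\CC)$. Since $\chi(\ph)=\chi(\gm)$, the field $\ph$ is regular semisimple outside $Y_\gm$. So $Y\subset Y_\gm$, and both sets have $n$ elements. Thus every point of $Y_\gm$ is a node of $\ph$. It suffices to find a trivialization $e$ of $E$ over $\Gm$ which is admissible at $\infty$ and satisfies $\ph_e=\gm$.

We first work at $\infty$. By Lemma~\ref{L:infty}(a), there is an admissible trivialization $e_\infty$ such that $x':=\Ad(b)\ph_{e_\infty}$ lies in $x+\ft\ps u$. Since $\chi(x')=\chi(x)$, we have $x'=w'x$ for some $w'\in W$. Therefore
\[
x'-x\in s\ft[s]\cap\ft\ps u=0.
\]
Let $\wt E$ be the pullback of $E$ to $X:=\Spec\CC[s^{\pm1}]$. Then $\wt e_\infty:=e_\infty b^{-1}$ is a section of $\wt E$ over $\CC\ls u$, and $\ph_{\wt e_\infty}=x$.

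Away from the preimage of $Y_\gm$, the local sections $\wt e$ of $\wt E$ with $\ph_{\wt e}=x$ form a $T$-torsor. In other words, they define a section of $\wt E/T$. Now consider the formal disc at a point above $Y_\gm$. By Lemma~\ref{L:node}, there $\ph$ is conjugate to a $\ft$-valued series. This series has the same invariants as $x$, so it is $W$-conjugate to $x$. Hence our section of $\wt E/T$ extends to all of $X$. Every $T$-torsor on $X$ is trivial, so there is a global section $\wt e$ of $\wt E$ with $\ph_{\wt e}=x$.

We have $\wt e=\wt e_\infty h$ for some $h\in T(\CC\ls u)$, and $\wt e$ is determined up to $T(\CC[s^{\pm1}])$. So there is a {\em unique} choice of $\wt e$ for which $h\in T(\CC\ps u)$ and $h\equiv1$ modulo $u$.

The fibers of $\wt E$ at $s$ and $\zeta s$ coincide, so we can define $(\theta\wt e)(s):=\wt e(\zeta s)\dot w$. By~\ref{E:not}(c), a section $\wt e$ is fixed by $\theta$ if and only if $\wt eb$ descends to the $t$-line. In particular, $\theta\wt e_\infty=\wt e_\infty$. Hence
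\[
\theta\wt e=\wt e_\infty\cdot\dot w^{-1}h(\zeta s)\dot w,
\]
and $\ph_{\theta\wt e}=x$ by~\eqref{Eq:equiv}. The uniqueness gives $\theta\wt e=\wt e$. Thus $e:=\wt eb$ is a trivialization of $E$ over $\Gm$, and $\ph_e=\gm$. Finally, $e=e_\infty\cdot b^{-1}hb$. The element $b^{-1}hb$ lies in $K_1$ and centralizes $\gm$, so it lies in $K$. Hence $e$ is admissible.

{\em Finiteness.} Let $Z_i$ be the irreducible components of $\Fl^P_\gm$. They are projective, so the sets $\iota(Z_i)$ are closed by Lemma~\ref{L:sep}. Let $U\subset\cM_{P,a}$ be a quasi-compact open subspace. Its $\CC$-points are covered by the countably many sets $\iota(Z_i)$. Since $\CC$ is uncountable, every irreducible component of $U$ lies in one of them. By injectivity, $\iota^{-1}(U)$ is then contained in a finite union $Z$ of the $Z_i$. The map $Z\to\cM_{P,a}$ is proper, hence so is $\iota^{-1}(U)\to U$. A proper morphism which is bijective on $\CC$-points is finite and bijective.
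\end{proof}

\section{Proof of Theorems~\ref{T:A} and~\ref{T:B}}\label{S:proofs}

We need the following standard facts about commuting Hamiltonians.

\begin{Lem}\label{L:sympl}
Let $(Z,\Omega)$ be a connected symplectic algebraic space of dimension $2d$, and let $f\colon Z\to V$ have Poisson commuting components.

(a) The closure $B$ of $f(Z)$ has dimension at most $d$.

(b) Assume that $f^{-1}(a)$ is non-empty of dimension $d$. Then there exist an open subspace $M\supset f^{-1}(a)$ of $Z$ and a completely integrable system $H\colon M\to\bA^d$ such that $H^{-1}(0)=f^{-1}(a)$ as sets.
\end{Lem}

\begin{proof}
(a) The Hamiltonian vector fields of the components of $f$ span an isotropic subspace at each point. So $df$ has rank at most $d$.

(b) By~(a) and the theorem on dimensions of fibers, $\dim B=d$. Choose an affine linear map $p\colon V\to\bA^d$ which is finite on $B$ and sends $a$ to $0$. Set $H:=p\circ f$. Remove from $Z$ the preimage of the finite set $(B\cap p^{-1}(0))\smallsetminus\{a\}$. Remove also the closed set where the fibers of $H$ have local dimension greater than $d$. The remaining open subspace $M$ contains $f^{-1}(a)$. The map $H\colon M\to\bA^d$ has smooth source and target and fibers of dimension $d$, so it is flat.

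It remains to show that a fiber $H^{-1}(c)$ is isotropic. This is \'etale local, so we may assume that $M$ is a variety and that $d>0$. Over a dense open subset of $\bA^d$ the map $H$ is smooth. There the tangent spaces to the fibers are spanned by commuting Hamiltonian vector fields, so these fibers are Lagrangian.

Take a line $\ell$ through $c$ which meets this open subset, and a coordinate $z$ on $\ell$ vanishing at $c$. Let $D$ be the normalization of $H^{-1}(\ell)_{\mathrm{red}}$. By flatness, all components of $D$ dominate $\ell$. Hence $\Omega\wedge dz=0$ on the smooth locus of $D$. At a general point of a component of the divisor $z=0$, the variety $D$ is smooth, and $z=z_1^j$ for a local analytic coordinate $z_1$. Then $\Omega\wedge dz_1=0$, so $\Omega$ restricts to zero on this component. These components map finitely onto those of $H^{-1}(c)$, and the assertion follows.
\end{proof}

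\begin{Emp}
{\bf Proof of Theorem~\ref{T:A}.}
By Corollary~\ref{C:red}(b) and Lemma~\ref{L:sep}, the space $\cM_I$ is separated and symplectic of pure dimension $2\dt$, and the components of $f$ commute on it. By Proposition~\ref{P:fiber}, the map $\iota\colon\Fl_\gm\to\cM_{I,a}$ is finite and bijective. So $\cM_{I,a}$ is non-empty, connected and of dimension $\dt$. Now apply Lemma~\ref{L:sympl}(b) to the connected component of $\cM_I$ which contains it. \qed
\end{Emp}

\begin{Emp}
{\bf Proof of Theorem~\ref{T:B}.}
Since $\res$ is smooth, $\cM_{P,\bO}$ is dense in $\cM_{P,\ov\bO}$. So every irreducible component $Z$ of $\cM_{P,\ov\bO}$ is the closure of a connected component of $\cM_{P,\bO}$. By Corollary~\ref{C:red}(b) and Lemma~\ref{L:sympl}(a),
\[
\dim Z=2(\dt-d_\bO)\quad\text{and}\quad\dim\ov{f(Z)}\leq\dt-d_\bO.
\]
Hence every irreducible component of $Z\cap\cM_{P,a}$ has dimension at least $\dt-d_\bO$. By Proposition~\ref{P:fiber}, the same bound holds for every irreducible component of the closed set
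\[
\iota^{-1}(\cM_{P,\ov\bO})=\bigcup_{\bO'\subset\ov\bO}\Fl^P_{\gm,\bO'}.
\]
By~\eqref{Eq:upper}, the strata with $\bO'\neq\bO$ have dimension at most $\dt-d_{\bO'}<\dt-d_\bO$. So the generic point of each component lies in $\Fl^P_{\gm,\bO}$, which proves~(b). Applying~\eqref{Eq:upper} to $\bO$ itself, we get~(a). \qed
\end{Emp}

We add two consequences of the construction.

\begin{Cor}\label{C:ell}
Assume that $\gm$ is elliptic. Then there exist an analytic open neighborhood $M'\subset M_\gm$ of $H^{-1}(0)$ and a ball $\Delta\subset\CC^\dt$ around $0$ such that $H\colon M'\to\Delta$ is proper and surjective. Its general fiber is a finite disjoint union of abelian varieties of dimension $\dt$.
\end{Cor}

\begin{proof}
The complex manifold $M_\gm$ is Hausdorff, and $H^{-1}(0)$ is compact. Choose a relatively compact open neighborhood $M''$ of $H^{-1}(0)$ and a ball $\Delta$ disjoint from $H(\partial M'')$. Then $M':=M''\cap H^{-1}(\Delta)$ is proper over $\Delta$. The map $M'\to\Delta$ is also open, so it is surjective.

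A connected component of a smooth fiber is a compact manifold whose tangent bundle is trivialized by commuting vector fields. So it is a complex torus. It is also a connected component of a fiber of the algebraic map $H$. Hence it is Moishezon, and therefore an abelian variety.
\end{proof}

Forgetting the Iwahori structure gives a map $\cM_I\to\cM_P$. It is the pullback of the Springer resolution of $L$ along $\res$, and $\iota$ intertwines it with $\Fl_\gm\to\Fl^P_\gm$.

\begin{Prop}\label{P:slodowy}
Let $q\in\Fl^P_{\gm,\bO}$ and $e\in\bO$. There exist an \'etale neighborhood $U$ of $\iota(q)$ in $\cM_P$ and a smooth morphism $U\to S_e\cap\cN_L$ of relative dimension $2(\dt-d_\bO)$, sending the marked point to $e$, such that
\[
U\times_{\cM_P}\cM_I\simeq U\times_{S_e\cap\cN_L}\wt S_e.
\]
In particular, if $\dt=d_\bO$, then near $\iota(q)$ the map $\cM_I\to\cM_P$ is \'etale locally isomorphic to $\wt S_e\to S_e\cap\cN_L$.
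\end{Prop}

\begin{proof}
By Corollary~\ref{C:red}(a), the space $Z:=\cM^+_P\times_{[\fl/L]}S_e$ is smooth over both $\cM^+_P$ and $S_e$. Choose a point $z\in Z$ above $(\iota(q),e)$. By~\eqref{Eq:upper}, we have $\dim S_e=2d_\bO+r\leq2\dt+r$. So a general subspace of $T_zZ$ of dimension $2\dt+r$ maps isomorphically onto the tangent space of $\cM_P^+$, and it maps onto that of $S_e$.

In an \'etale chart of $Z$, choose a smooth subvariety $Z'$ through $z$ with this tangent space. After shrinking, $Z'$ is \'etale over $\cM^+_P$ and smooth over $S_e$. Let $U\subset Z'$ be the preimage of $S_e\cap\cN_L$. Both fiber products in the statement are pullbacks of the Springer resolution along the same map $U\to[\cN_L/L]$.
\end{proof}

\section{Proof of Proposition~\ref{P:main}}\label{S:main}

We fix a point $(E,\ph,Y)\in\cU_n(\CC)$ and keep the notation of~\ref{E:cot} and~\ref{E:nodes}.

\begin{Emp}\label{E:step1}
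For $y\in Y$, let $\fu_y\subset\fs_y$ be the orthogonal complement of $\ph'_y$. Since $\ph'_y$ is regular semisimple, we have $\fs_y=\CC\ph'_y\oplus\fu_y$. Moreover, $\kappa$ is non-degenerate on the plane $\fu_y$, and $\ad\ph'_y$ acts invertibly on it.

Evaluation at $y$, followed by orthogonal projection, gives maps $\cA^\perp\to\fs_y\to\fu_y$. They kill $[\cA,\ph]$, because $\fs_y$ commutes with $\ph(y)$. So they induce maps
\[
\rho_\fs\colon\bH^1(C)\to\bigoplus_{y\in Y}\fs_y\quad\text{and}\quad\rho_\fu\colon\bH^1(C)\to\bigoplus_{y\in Y}\fu_y.
\]
By~\ref{E:nodes}(a), the space $\cU_n$ is cut out \'etale locally in $\cU\times\Gm^n$ by $3n$ equations, whose differential is
\[
\bH^1(C)\oplus\CC^Y\to\bigoplus_{y\in Y}\fs_y,\qquad(v,(c_y))\mapsto\rho_\fs(v)+(c_y\ph'_y)_y.
\]
This map is surjective if and only if $\rho_\fu$ is. Its kernel projects isomorphically onto $\ker\rho_\fu$. So for part~(a) we have to show that $\rho_\fu$ is surjective and that $\Omega$ is non-degenerate on $\ker\rho_\fu$.
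\end{Emp}

\begin{Emp}\label{E:step2}
Set $\cB:=\ker(\cA^\perp\to\bigoplus_y\fu_y)$. The sheaf $\cB^\perp\supset\cA$ consists of the sections of $\cA$ which are allowed a simple pole at each $y\in Y$, with polar coefficient in $\fu_y$. Since $\fu_y$ commutes with $\ph(y)$, we have $[\cB^\perp,\ph]\subset\cA^\perp$. Thus we get inclusions of complexes
\[
C':=[\cA\to\cB]\ \subset\ C\ \subset\ C'':=[\cB^\perp\to\cA^\perp].
\]

We claim that $C'\to C''$ is a quasi-isomorphism. The quotient $C''/C'$ is the direct sum of complexes $[\fu_y\to\fu_y]$, supported at the points $y\in Y$. To compute the differential, trivialize $E$ near $y$ and take $v\in\fu_y$. The section $[(t-y)^{-1}v,\ph]$ takes the value $[v,\frac{d\ph}{dt}(y)]$ at $y$. The projection to $\fs_y$ commutes with $\ad v$, so the differential sends $v$ to $[v,\ph'_y]$. This map is bijective by~\ref{E:step1}, and the claim follows.
\end{Emp}

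\begin{Emp}\label{E:step3}
The complex $C''$ is the Serre dual of $C'$. By~\ref{E:step2}, we get
\[
\bH^2(C')^*\simeq\bH^0(C'')\simeq\bH^0(C')\subset\bH^0(C)=0.
\]
So the long exact sequence of the pair $C'\subset C$ reduces to
\[
0\to\bH^1(C')\to\bH^1(C)\overset{\rho_\fu}{\longrightarrow}\bigoplus_{y\in Y}\fu_y\to0.
\]
Hence $\cU_n$ is smooth of dimension $\dim\cU-2n$ at our point, with tangent space $\bH^1(C')$.

Formula~\eqref{Eq:form} also defines the Serre duality pairing between $\bH^1(C')$ and $\bH^1(C'')$. So the restriction of $\Omega$ to $\bH^1(C')$ is this perfect pairing, composed with the isomorphism $\bH^1(C')\to\bH^1(C'')$. It is therefore non-degenerate, and part~(a) is proved.
\end{Emp}

\begin{Emp}
For part~(b), let $Q\subset\bH^1(C')$ be the kernel of $df$. The Hamiltonian vector fields of the components of $f$ span the $\Omega$-orthogonal complement $Q^\Omega$. So we have to show that $Q^\Omega\subset Q$.

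The differential $df$ sends the class of $(\xi_{ij},\psi_i)$ to $d\chi_\ph(\psi_i)$, and this can be computed at the generic point of $\bP^1$. Let $\cJ\subset\cA$ be the kernel of $\ad\ph$, and let $Q_0$ be the image of $H^1(\cJ)$ in $\bH^1(C')$. Classes in $Q_0$ are represented by cocycles with $\psi_i=0$. Hence $Q_0\subset Q$.

Now take $v=(\xi_{ij},\psi_i)\in Q_0^\Omega$. Since $\cJ$ is orthogonal to $[\cA,\ph]$, the functionals $\kappa(\,\cdot\,,\psi_i)\,dt/t$ glue to a global section of $\cJ^\vee\otimes\omega$. By~\eqref{Eq:form}, this section pairs to zero with $H^1(\cJ)$, so it vanishes by Serre duality. Thus, at the generic point, $\psi_i$ is orthogonal to the kernel of $\ad\ph$, and so it lies in the image of $\ad\ph$. The invariance of $\chi$ gives $d\chi_\ph(\psi_i)=0$, that is, $v\in Q$.

We have shown that $Q_0^\Omega\subset Q$. Taking orthogonal complements, we obtain $Q^\Omega\subset Q_0\subset Q$. \qed
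\end{Emp}

\end{document}
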